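\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Strong exceptional collections of vector bundles]{Strong
exceptional collections of vector bundles on rational surfaces and
toric towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth projective rational surface, and so every
toric surface, has a full strong exceptional collection of vector
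bundles. In any dimension, the same holds for varieties built from a
point by projective bundles and by blow-ups whose centres have such
collections. In particular, every complete toric manifold is dominated
birationally by one with such a collection. We also show that the
ranks of the bundles cannot be bounded, even on toric surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a projective toric manifold with Landau--Ginzburg mirror
$(Y,W)$. Chan \cite{Chan} showed that the SYZ transformation matches
line bundles on $X$ with classes of Lagrangian sections of $(Y,W)$. He
asked for an extension to the derived category $D(X)=D^bCoh(X)$, in
which bundles of higher rank would appear as Lagrangian
multi-sections. The categories on the two sides are known to be
equivalent \cite{Abouzaid}, \cite{FLTZ}, \cite{Kuwagaki}. Their
simplest possible description would be a finite ordered list of
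generating branes, with only scalar endomorphisms, and with all
morphisms running forwards and lying in degree zero. On $X$ such a
list is a \emph{full strong exceptional collection}. It identifies
$D(X)$ with the derived category of an acyclic quiver with relations
\cite{Bondal}.

King \cite{King} conjectured that such a collection can always be made
of line bundles, that is, of Lagrangian sections. Hille and Perling
\cite{HP06}, \cite{HP11} showed that this fails for toric surfaces,
and Efimov \cite{Efimov} that it fails for toric Fano manifolds.
Several substitutes are known. Kawamata \cite{Kawamata} constructed
full exceptional collections, which need not be strong. Hille and
Perling \cite{HP14} constructed tilting bundles on all rational
surfaces, whose summands need not be exceptional. In \cite{Cox}, a
version of King's statement is proved after enlarging the category.
This leaves the following\\

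\noindent\textbf{Question: }\textit{Does every projective toric
manifold have a full strong exceptional collection, once bundles of
higher rank are allowed?}\\

\noindent To our knowledge this was open for surfaces, even when
arbitrary complexes are allowed. We answer it for all rational
surfaces, and for a large class of varieties in every dimension. All
varieties are smooth, connected and defined over $\mathbb{C}$, and
they are projective unless we say otherwise.

\begin{thm}\label{main}
Let $X_k\to\dots\to X_1\to X_0$ be a sequence of morphisms in which
$X_0$ is a point. Suppose that each morphism is either the
projectivization of a vector bundle, or the blow-up of a smooth
subvariety that has a full strong exceptional collection of vector
bundles. Then $X_k$ has a full strong exceptional collection of vector
bundles.
\end{thm}

A \emph{toric tower} is a toric manifold obtained from a point by
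projectivizing sums of line bundles and blowing up orbit closures, in
any order.

\begin{cor}\label{cor}
The following have full strong exceptional collections of vector
bundles.
\begin{enumerate}
\item[1.] Every rational surface, and in particular every toric
surface.
\item[2.] Every toric tower. Every complete toric manifold is the
image of a toric tower under a toric birational morphism.
\item[3.] The moduli spaces $\overline{M}_{0,n}$.
\end{enumerate}
\end{cor}

The bundles we construct have large rank, and this cannot be avoided.
For rank one, the next theorem is contained in the classification of
\cite{HP11}.

\begin{thm}\label{ranks}
For every $R$ there is an $m_0$ such that a toric surface with more
than $m_0$ invariant curves has no full strong exceptional collection
of vector bundles of rank at most $R$.
\end{thm}

The difficulty in Theorem~\ref{main} lies in the blow-ups. Orlov's
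formula \cite{Orlov} adds torsion sheaves to the collection. When
centres are infinitely near, two of these sheaves can have both a
$\Hom$ and an $\Ext^1$ between them. Hille and Perling \cite{HP14}
remove such extensions by forming universal extensions, at the cost of
creating nilpotent endomorphisms. We also use a universal extension,
but only with the first bundle of the collection. Before doing so, we
make that bundle very large by mutating the first two members many
times. The torsion sheaf and the large bundle then form a new pair that
can be mutated indefinitely, so the process can be repeated.

Section~\ref{sec2} reviews mutations of a pair, and Section~\ref{sec3}
introduces the class of collections on which we argue by induction.
Theorem~\ref{main} and Corollary~\ref{cor} are proved in
Section~\ref{sec4}, and Theorem~\ref{ranks} in Section~\ref{sec5}.
Section~\ref{sec6} returns to the mirror and says what remains open.
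Projective bundles are treated in the appendix.

\section{Exceptional pairs and their mutations}\label{sec2}

A sequence $(E_1,\dots,E_m)$ in $D(X)$ is \emph{exceptional} if
$\RHom(E_i,E_i)=\mathbb{C}$ and $\RHom(E_j,E_i)=0$ for $j>i$. It is
\emph{strong} if every $\RHom(E_i,E_j)$ is concentrated in degree zero,
and \emph{full} if it generates $D(X)$ as a triangulated category. We
say that a sheaf $F$ is \emph{spanned} by a sheaf $A$ if the evaluation
map $\Hom(A,F)\otimes A\to F$ is surjective. An object $A\in D(X)$ is a
vector bundle if and only if $\RHom(A,\cO_x)$ is concentrated in degree
zero for every closed point $x$.

Let $(Q_0,Q_1)$ be a strong exceptional pair with
$t=\dim\Hom(Q_0,Q_1)\geq3$. Put $U_l=\Hom(Q_{l-1},Q_l)$, and define
$Q_2,Q_3,\dots$ inductively by the triangles
\begin{equation}\label{mut}
Q_{l-1}\longrightarrow U_l^*\otimes Q_l\longrightarrow Q_{l+1}
\longrightarrow Q_{l-1}[1].
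\end{equation}
Each $(Q_l,Q_{l+1})$ is a strong exceptional pair with
$U_{l+1}=U_l^*$, and all these pairs generate the same subcategory.

The algebra $\Lambda=\End(Q_0\oplus Q_1)$ is the path algebra of the
Kronecker quiver with $t$ arrows. It is hereditary, and a module over
it is a linear map $U_1\otimes V_1\to V_0$. Put
$M(F)=\RHom(Q_0\oplus Q_1,F)$ and $P_l=M(Q_l)$. We use the following
standard facts; see \cite{Bondal} and \cite[Chapter VIII]{ARS}.
\begin{itemize}
\item We have $\RHom(Q_l,F)=\RHom_\Lambda(P_l,M(F))$ for all
$F\in D(X)$.
\item The $P_l$ are the indecomposable preprojective modules. Their
dimension vectors $(\dim V_1,\dim V_0)$ are
$(0,1),(1,t),(t,t^2-1),\dots$, and both entries increase with $l$.
Moreover $\Hom(P_l,P_0)=0$ for $l\geq1$.
\item If a module $M$ has no preprojective direct summand, then
$\Ext^1(P_l,M)=0$ for all $l$.
\end{itemize}

\begin{defn}
An object $F$ is \emph{positive} for the pair $(Q_0,Q_1)$ if
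$\RHom(Q_l,F)$ is concentrated in degree zero for all $l\geq0$.
\end{defn}

If $F$ is positive, then (\ref{mut}) shows that composition is
surjective:
\begin{equation}\label{factor}
U_l\otimes\Hom(Q_l,F)\twoheadrightarrow\Hom(Q_{l-1},F)\qquad(l\geq1).
\end{equation}
Hence every morphism $Q_0\to F$ is a sum of morphisms that factor
through $Q_l$.

\begin{lem}\label{crit}
Suppose that $M(F)$ is a module whose structure map
$\mu:U_1\otimes V_1\to V_0$ is surjective. Then $F$ is positive in each
of the following cases.
\begin{enumerate}
\item[1.] $\dim V_0<t$.
\item[2.] $\dim V_1<t$, and there is no hyperplane $V'\subset V_1$ with
$\ker\mu\subset U_1\otimes V'$.
\item[3.] There is a positive $F'$ with a morphism $F'\to F$ that is
surjective on $\Hom(Q_1,-)$.
\item[4.] $F$ and all the $Q_l$ are sheaves, $\Hom(F,Q_l)=0$ for all
$l$, and the evaluation map $V_1\otimes Q_1\to F$ is surjective with
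kernel spanned by $Q_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Surjectivity of $\mu$ excludes a summand $P_0$. In case 1, the other
$P_l$ are too large to be summands. In case 2, the $P_l$ with $l\geq2$
are too large. The structure map of $P_1$ is injective, so a summand
$P_1$ would give a hyperplane $V'$ of the excluded kind. In case 3,
$M(F)$ is a quotient of $M(F')$, and $\Ext^1(P_l,-)$ is right exact.

In case 4, suppose that $M(F)\to P_l$ is a surjection. Its composite
with the surjection $M(V_1\otimes Q_1)\to M(F)$ comes from a nonzero
morphism $g:V_1\otimes Q_1\to Q_l$. This $g$ kills every morphism from
$Q_0$ to the kernel of the evaluation map, and so it kills that kernel.
It therefore descends to a nonzero morphism $F\to Q_l$, a
contradiction.
\end{proof}

\section{A class of exceptional collections}\label{sec3}

\begin{defn}\label{headed}
A strong exceptional collection of vector bundles
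$$\cE=(Q_0,Q_1,F_1,\dots,F_s)$$
is \emph{headed}, with \emph{head} $(Q_0,Q_1)$, if
$\dim\Hom(Q_0,Q_1)\geq3$ and
\begin{enumerate}
\item[1.] all skyscraper sheaves are positive for the head, that is,
all the $Q_l$ are vector bundles;
\item[2.] every $F_j$ is positive for the head and is spanned by $Q_0$.
\end{enumerate}
\end{defn}

For a headed collection, the triangles (\ref{mut}) are exact sequences
of vector bundles
\begin{equation}\label{ses}
0\to Q_{l-1}\to U_l^*\otimes Q_l\to Q_{l+1}\to0\qquad(l\geq1).
\end{equation}
By (\ref{factor}), every $F_j$ is spanned by $Q_l$. So for each $l$,
$$\cE_l=(Q_l,Q_{l+1},F_1,\dots,F_s)$$
is again a headed collection, and it generates the same subcategory as
$\cE$. The pullback of a headed collection to a blow-up is headed,
because pullback is fully faithful.\\

\noindent\textbf{Example 1.} For $n\geq2$, the collection
$(\cO,\cO(1),\dots,\cO(n))$ on $\PP^n$ is full and headed. Skyscraper
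sheaves are positive by Lemma~\ref{crit}(1). The kernel of the
evaluation map $\cO(1)^{n+1}\to\cO(2)$ is the globally generated bundle
$\Omega^1(2)$, so $\cO(2)$ is positive by Lemma~\ref{crit}(4). For
$j>2$, apply Lemma~\ref{crit}(3) to the map
$H^0(\cO(j-2))\otimes\cO(2)\to\cO(j)$.\\

The other basic examples, which include the Hirzebruch surfaces, are
given by the following proposition. Its proof is a verification using
Serre vanishing, and is given in the appendix.

\begin{prop}\label{bundle}
Let $T$ be $\PP^1$ or a variety with a full headed collection, and let
$V$ be a vector bundle of rank at least two on $T$. Then the
projectivization of $V$ has a full headed collection.
\end{prop}

We next describe the sheaves that can be added to a headed collection.
Let $i:E\hookrightarrow X$ be a smooth divisor, let $G$ be a nonzero
vector bundle on $E$, and put $S=i_*G$ and $N=G(-E)$. Duality for $i$
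gives an isomorphism, natural in $F\in D(X)$,
\begin{equation}\label{dual}
\RHom_X(S,F)=\RHom_E(N,Li^*F)[-1].
\end{equation}
In particular, if $F$ is a vector bundle, then $\Hom(S,F)=0$ and
$\Ext^1(S,F)=\Hom_E(N,F|_E)$.

\begin{defn}
A sheaf $S$ of this form is \emph{compatible} with the headed
collection $\cE$ if
\begin{enumerate}
\item[(a)] $\Ext^p(S,F)=0$ for all $p\geq2$ and all members $F$ of
$\cE$;
\item[(b)] the composition map
$\Ext^1(S,Q_0)\otimes\Hom(Q_0,F_j)\to\Ext^1(S,F_j)$ is surjective for
all $j$;
\item[(c)] $N$ is a subbundle of a direct sum of copies of $Q_0|_E$.
\end{enumerate}
\end{defn}

\begin{lem}\label{advance}
If $S$ is compatible with $\cE$, then it is compatible with every
$\cE_l$. Moreover, for $l\geq1$ there is an exact sequence
\begin{equation}\label{extses}
0\to\Ext^1(S,Q_{l-1})\to U_l^*\otimes\Ext^1(S,Q_l)\to
\Ext^1(S,Q_{l+1})\to0.
\end{equation}
\end{lem}

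\begin{proof}
Condition (a) for all $Q_l$ follows from (\ref{ses}) by induction, and
this gives (\ref{extses}). Condition (b) for $Q_l$ holds because the
morphisms $Q_0\to F_j$ are sums of morphisms through $Q_l$. By
(\ref{ses}), $Q_0$ is a subbundle of a sum of copies of $Q_l$, which
gives (c).
\end{proof}

\section{Blowing up}\label{sec4}

The main step is to absorb one torsion sheaf into the head.

\begin{prop}\label{absorb}
Let $\cE$ be a headed collection. Let $S$ be an exceptional sheaf that
is compatible with $\cE$ and satisfies $\RHom(F,S)=0$ for all members
$F$ of $\cE$. Then the subcategory generated by $S$ and $\cE$ is
generated by a headed collection $\cE'$ with the following property. If
$S'$ is compatible with $\cE$ and $\Ext^p(S',S)=0$ for $p\geq2$, then
$S'$ is compatible with $\cE'$.
\end{prop}

\begin{proof}
Put $r_l=\dim\Ext^1(S,Q_l)$. These integers are positive by (c), and
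$r_{l+1}=tr_l-r_{l-1}$ by (\ref{extses}). They cannot decrease forever.
Once $r_l\geq r_{l-1}$, we have $r_{l+1}\geq2r_l$ because $t\geq3$. So
we can choose $l\geq2$ such that
\begin{equation}\label{choice}
r_{l-2}<r_{l-1},\qquad
u:=r_l>\max_j\big\{t,\ \rk G,\ \dim\Ext^1(S,F_j)\big\}.
\end{equation}
By (a), the pair $(A_0,A_1)=(S[-1],Q_l)$ is strong exceptional, with
$\dim\Hom(A_0,A_1)=u>3$. Let $A_2,A_3,\dots$ be its mutations. The
first of them is the universal extension
\begin{equation}\label{univ}
0\to\Ext^1(S,Q_l)^*\otimes Q_l\to A_2\to S\to0.
\end{equation}
We define
$$\cE'=(A_1,A_2,Q_{l+1},F_1,\dots,F_s).$$
This is a mutation of the exceptional collection
$(S[-1],Q_l,Q_{l+1},F_1,\dots,F_s)$, so it is exceptional and generates
the required subcategory. The bundles $Q_{l+1}$ and $F_j$ are spanned
by $A_1=Q_l$. To prove that $\cE'$ is headed, it remains to show that
$\RHom(A_n,F)$ is concentrated in degree zero for all $n\geq1$, when
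$F$ is $F_j$, $Q_{l+1}$ or a skyscraper sheaf. We apply
Section~\ref{sec2} to the pair $(A_0,A_1)$. From now on $M$ and $P_n$
refer to this pair.

\emph{The bundles $F_j$.} The module $M(F_j)$ is
$$\Ext^1(S,Q_l)\otimes\Hom(Q_l,F_j)\to\Ext^1(S,F_j).$$
This map is surjective by Lemma~\ref{advance}, and its target has
dimension less than $u$. So Lemma~\ref{crit}(1) applies.

\emph{The bundle $Q_{l+1}$.} Here $V_1=\Hom(Q_l,Q_{l+1})=U_l^*$ has
dimension $t<u$. The structure map is the surjection in (\ref{extses}),
whose kernel is $\Ext^1(S,Q_{l-1})$. Suppose that this kernel lies in
$\Ext^1(S,Q_l)\otimes\lambda^\perp$ for some nonzero $\lambda\in U_l$.
Then the map
$$\lambda_*:\Ext^1(S,Q_{l-1})\to\Ext^1(S,Q_l)$$
is zero. We have $U_l=U_{l-1}^*$. By (\ref{extses}) with index $l-1$,
the map $\lambda_*$ sends $x$ to the class of $\lambda\otimes x$ modulo
a subspace of dimension $r_{l-2}$. Since $r_{l-2}<r_{l-1}$, it is not
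zero. So Lemma~\ref{crit}(2) applies.

\emph{Skyscraper sheaves.} If $x\notin E$, then $M(\cO_x)$ is a module
with $V_0=0$, and Lemma~\ref{crit}(1) applies. Let $x\in E$. The
complex $Li^*\cO_x$ has cohomology $\cO_x$ in degrees $0$ and $-1$. By
(\ref{dual}), $M(\cO_x)$ has two cohomology modules. In degree $-1$ it
has a sum of copies of $P_0$. In degree $0$ it has the module
$$M^0:\quad\Hom_E(N,Q_l|_E)\otimes(Q_l|_x)^*\to(N|_x)^*.$$
This map is surjective by (c), and its target has dimension $\rk G<u$.
So $M^0$ has no preprojective summand, and $\RHom(P_n,M^0)$ lies in
degree zero. For $n\geq1$ we have $\Hom(P_n,P_0)=0$, so
$\RHom(P_n,P_0[1])$ also lies in degree zero. Hence the same is true of
$\RHom(A_n,\cO_x)$.

Thus $\cE'$ is headed. Now let $S'$ be as in the statement. It is
compatible with $\cE_l$ by Lemma~\ref{advance}. Condition (a) for $A_2$
follows from (\ref{univ}). Condition (b) for $Q_{l+1}$ follows from
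(\ref{extses}) for $S'$. All the other conditions for $\cE'$ are among
those for $\cE_l$, because the two collections have the same first
member.
\end{proof}

\noindent\textbf{Example 2.} On $\PP^2$, the mutations of
$(\cO,\cO(1))$ have ranks $1,1,2,5,13,\dots$. Blow up a point and take
$S=\cO_E(-1)$. Then $r_l=\rk Q_l$, and (\ref{choice}) holds for $l=3$.
We obtain a full headed collection with ranks $5,25,13,1$. The argument
can now be repeated at any point of the new surface, including the
points of $E$.

\begin{thm}\label{blowup}
Suppose that $X$ has a full headed collection. Let $Z\subset X$ be a
smooth subvariety with a full exceptional collection of vector bundles
$(G_1,\dots,G_q)$ such that $\Ext^p(G_j,G_{j'})=0$ for all $p\geq2$.
Then the blow-up of $X$ along $Z$ has a full headed collection.
\end{thm}

\begin{proof}
We may assume that $Z$ has codimension $c\geq2$. Let
$\pi:\tilde X\to X$ be the blow-up, let $i:E\to\tilde X$ be the
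exceptional divisor, and let $f:E\to Z$ be the projection. Put
$\cO_E(1)=\cO(-E)|_E$. For $b\geq0$ we have $Rf_*\cO_E(b)=\Sym^bC$,
where $C$ is the conormal bundle of $Z$. By \cite{Orlov}, the functors
$\Phi_a(G)=i_*(f^*G\otimes\cO_E(-a))$ are fully faithful, and there is
a semiorthogonal decomposition
\begin{equation}\label{orlov}
D(\tilde X)=\langle\Phi_{c-1}D(Z),\dots,\Phi_1D(Z),\pi^*D(X)\rangle.
\end{equation}
Fix an ample line bundle $L$ on $Z$. Choose integers
$0\ll n_1\ll\dots\ll n_{c-1}$, and put
$$S_{a,j}=\Phi_a(G_j\otimes L^{-n_a}).$$
The bundle $N$ attached to $S_{a,j}$ is
$f^*(G_j\otimes L^{-n_a})\otimes\cO_E(1-a)$. For a vector bundle $F$ on
$X$, formula (\ref{dual}) gives
$$\RHom(S_{a,j},\pi^*F)=
R\Gamma(Z,F|_Z\otimes G_j^*\otimes\Sym^{a-1}C\otimes L^{n_a})[-1].$$

Let $\cE$ be the given collection on $X$. We claim that each $S_{a,j}$
is compatible with $\pi^*\cE$. Condition (a) is Serre vanishing on $Z$.
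Condition (b) is Serre vanishing for the kernels of the evaluation maps
from $Q_0$ onto the last $s$ members of $\cE$. Condition (c) holds
because $N^*\otimes\pi^*Q_0|_E$ is globally generated for large $n_a$.

We also claim that $\Ext^p(S_{a',j'},S_{a,j})=0$ for $p\geq2$ and
$a'\geq a$. For $a'=a$ this is the hypothesis on $Z$. Let $a'>a$. For a
bundle $G$ on $E$, the complex $Li^*i_*G$ has cohomology $G$ in degree
$0$ and $G(-E)$ in degree $-1$. So by (\ref{dual}), the complex
$\RHom(S_{a',j'},S_{a,j})$ is an extension of the two complexes
$$R\Gamma(Z,G_{j'}^*\otimes G_j\otimes\Sym^{a'-a-e}C\otimes
L^{n_{a'}-n_a})[-e],\qquad e=0,1.$$
The claim follows from Serre vanishing.

By (\ref{orlov}), the sheaves $S_{a,j}$ followed by $\pi^*\cE$ form a
full exceptional collection. Apply Proposition~\ref{absorb} to these
sheaves one at a time, from right to left. At each stage the remaining
sheaves stay compatible, by the second claim. They are also right
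orthogonal to the collection constructed so far. At the end we have a
full headed collection on $\tilde X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By induction, each $X_i$ is a point, is $\PP^1$, or has a full headed
collection. The inductive steps are Example~1,
Proposition~\ref{bundle} and Theorem~\ref{blowup}. A point and $\PP^1$
have the collections $(\cO)$ and $(\cO,\cO(1))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
1. A rational surface is $\PP^2$, or is obtained from a Hirzebruch
surface by successively blowing up points.

2. Every orbit closure in a toric tower is a toric tower, by induction
on the length of the tower. Indeed, in a split projective bundle, an
orbit closure is a split projective bundle over an orbit closure of the
base. In a toric blow-up, an orbit closure either lies in the
exceptional divisor, which is a split projective bundle over the
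centre, or is the blow-up of an orbit closure along a smaller (possibly
empty) one. The first assertion now follows from Theorem~\ref{main} by
induction on the dimension.

The second assertion follows from a theorem of De Concini and Procesi
\cite{DP}. Given two complete toric manifolds with the same torus, the
first can be blown up repeatedly along orbit closures of codimension
two until it dominates the second. We take the first to be $\PP^n$.

3. By Keel \cite{Keel}, $\overline{M}_{0,n+1}$ is obtained from
$\overline{M}_{0,n}\times\PP^1$ by successive blow-ups, with centres of
the form $\overline{M}_{0,a}\times\overline{M}_{0,b}$ where $a,b<n$.
External products of full strong exceptional collections are full,
strong and exceptional. So we conclude by induction on $n$.
\end{proof}

\section{The ranks cannot be bounded}\label{sec5}

Let $X$ be a toric surface. Its boundary $D=D_1+\dots+D_m$ is an
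anticanonical cycle of rational curves. The groups $K_0(X)$ and
$\mathrm{Pic}(X)$ have ranks $m$ and $m-2$. For a bundle $E$, put
$r(E)=\rk E$ and $d(E)=-K_X\cdot c_1(E)$. A \emph{chain} is a connected
union of some, but not all, of the $D_a$.

We use mirror symmetry for the cycle $D$, in the following form, due to
Lekili and Polishchuk \cite{LP} and Opper \cite{Opper}. The category
$D^bCoh(D)$ is the wrapped Fukaya category of a torus with $m$
punctures. Indecomposable objects correspond to graded curves with
local systems, and the non-perfect ones correspond to arcs joining
punctures. A perfect object $V$ with
$\RHom(V,V)=\mathbb{C}\oplus\mathbb{C}[-1]$ is called spherical, and
corresponds to a non-separating simple closed curve. The Euler form
between a perfect object and any other object is the algebraic
intersection number. For spherical objects on non-isotopic curves, the
total dimension of $\RHom$ is the geometric intersection number.

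\begin{lem}\label{annulus}
Let $E,E'$ be exceptional bundles of the same rank, with
$\RHom(E,E')=\RHom(E',E)=0$. Then $|(c_1(E)-c_1(E'))\cdot\Gamma|\leq1$
for every chain $\Gamma$.
\end{lem}

\begin{proof}
Apply Serre duality to the sequence $0\to K_X\to\cO_X\to\cO_D\to0$. It
shows that $E|_D$ and $E'|_D$ are spherical and mutually orthogonal. So
they are represented by disjoint non-separating simple closed curves
$\gamma$ and $\gamma'$, which bound an annulus in the closed torus.
Both objects have the same nonzero Euler pairing with the skyscraper
sheaf of a smooth point. Hence $\gamma-\gamma'$ is, up to sign, the
oriented boundary of that annulus. The sheaf $\cO_\Gamma$ corresponds
to an arc, and an arc has intersection number $0$ or $\pm1$ with such a
boundary. Finally, $\chi(E|_D,\cO_\Gamma)=r(E)-c_1(E)\cdot\Gamma$, and
similarly for $E'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ranks}]
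Let $(E_1,\dots,E_m)$ be a full strong exceptional collection of
bundles of rank at most $R$. Write $r_i=r(E_i)$, $d_i=d(E_i)$ and
$\mu_i=d_i/r_i$. Riemann--Roch gives
$\chi(E_i,E_j)-\chi(E_j,E_i)=r_id_j-r_jd_i$. Since the collection is
strong, the $\mu_i$ are nondecreasing, and
\begin{equation}\label{euler}
\chi(E_i,E_j)=\delta_{ij}+\max(r_id_j-r_jd_i,0).
\end{equation}
For classes $x,y$ of rank zero, we have $\chi(x,y)=-c_1(x)\cdot c_1(y)$.

Divide the collection into \emph{blocks} according to the value of
$(r_i,d_i)$. We first bound the number $b$ of blocks. For $i<j$, put
$x_{ij}=c_1(E_i)/r_i-c_1(E_j)/r_j$. By (\ref{euler}),
$$x_{ij}^2=\mu_j-\mu_i-r_i^{-2}-r_j^{-2},\qquad
x_{ij}\cdot x_{i'j'}=0\quad\text{if } i<j<i'<j'.$$
By the Hodge index theorem, we cannot have both $\mu_j-\mu_i>2$ and
$\mu_{j'}-\mu_{i'}>2$ with $i<j<i'<j'$. The $\mu_i$ have denominators
at most $R$, so $b$ is bounded in terms of $R$.

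Distinct members of a block $B$ are mutually orthogonal. Put
$\Gamma_a=D_1+\dots+D_a$ for $0\leq a<m$. By Lemma~\ref{annulus}, the
function $E\mapsto c_1(E)\cdot\Gamma_a$ on $B$ is a constant plus the
indicator function of a subset $I_B(a)\subset B$. Apply the lemma to
the chain $\Gamma_{a'}-\Gamma_a$, where $a<a'$. It shows that one of
$I_B(a)$ and $I_B(a')$ contains the other.

Suppose that $m$ is sufficiently large in terms of $b$. Apply the
Erd\H{o}s--Szekeres theorem on monotone subsequences to $|I_B(a)|$,
once for each block. We obtain $a_0<\dots<a_{2b}$ such that the sets
$I_B(a_k)$ are monotone in $k$ for every $B$. Put
$C_k=\Gamma_{a_k}-\Gamma_{a_{k-1}}$ for $1\leq k\leq2b$. On each block
$B$,
$$c_1(E)\cdot C_k=\text{constant}\pm\mathbf{1}_{J_{B,k}}(E),$$
where the sign depends only on $B$, and the sets
$J_{B,1},\dots,J_{B,2b}$ are disjoint.

Let $L\subset\mathrm{Pic}(X)_{\mathbb{R}}$ be spanned by the
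differences $c_1(E)-c_1(E')$ with $E$ and $E'$ in the same block. By
(\ref{euler}), $L$ is the orthogonal sum of the hyperplanes of
coordinate sum zero in the spaces $\mathbb{R}^B$, with the negative of
the Euclidean form. So $L$ has dimension $m-b$, and $L^\perp$ has
dimension $b-2$. Let $q_k$ be the projection of $C_k$ to $L^\perp$.
Computing the projections to $L$, we find
$$C_k\cdot C_l+\delta_{kl}\sum_B|J_{B,k}|
=q_k\cdot q_l+\sum_B\frac{|J_{B,k}|\,|J_{B,l}|}{|B|}.$$
The matrix on the right has rank at most $2b-2$. The matrix on the left
is tridiagonal of size $2b$, and its entries next to the diagonal all
equal $1$. So it has rank at least $2b-1$. This contradiction bounds
$m$ in terms of $R$.
\end{proof}

\section{Further remarks}\label{sec6}

\noindent\textbf{1.} On a toric tower, every step of the construction
can be carried out equivariantly, so the members of our collections are
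toric vector bundles. A toric vector bundle of rank $r$ determines a
tropical Lagrangian multi-section of degree $r$ \cite{Payne},
\cite{Suen}. By \cite{Abouzaid} and \cite{Kuwagaki}, the mirror of any
toric surface or toric tower therefore has a generating ordered list of
branes with all morphisms in degree zero, each lying over such a
multi-section. Theorem~\ref{ranks} says that their degrees cannot be
bounded. We do not claim that these branes are represented by smooth
Lagrangians; see \cite{OS} for that problem in rank two.\\

\noindent\textbf{2.} We have not answered the Question for all toric
manifolds of dimension at least three. The construction passes through
blow-ups, but not through blow-downs or flips. In particular, we make
no claim about Efimov's examples \cite{Efimov}.\\

\noindent\textbf{3.} Sections~\ref{sec2}--\ref{sec4} and the appendix
are valid over any algebraically closed field. Strong exceptional
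collections of bundles of high rank also arise from degenerations of
surfaces, in the work of Tevelev and Urz\'ua \cite{TU}. Those
collections live on a general smoothing. Theorem~\ref{blowup} needs no
generality assumption on the centres.

\appendix
\section{}

We prove Proposition~\ref{bundle}. The starting collection is the usual
one on a projective bundle \cite{Orlov}, \cite{CM}; the point is to
give it a head.

\begin{proof}[Proof of Proposition~\ref{bundle}]
The variety $T$ has a full strong exceptional collection of bundles
$(G_1,\dots,G_p)$ with two further properties. Every $G_j$ is spanned
by $G_1$, and $G_1$ is a subbundle of a sum of copies of $G_2$. For
$\PP^1$ take $(\cO,\cO(1))$. Otherwise take $\cE_1$ and use
(\ref{ses}).

Let $q:P\to T$ be the projective bundle, and let $L$ be ample on $T$.
Normalize $\cO_P(1)$ so that $q_*\cO_P(a)=\Sym^aV\otimes L^{an}$ for
$a\geq0$, after replacing $V$ by its dual if necessary. We take $n$
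large enough for the finitely many conditions below. Write
$G(a)=q^*G\otimes\cO_P(a)$. For $a'\geq a$,
$$\RHom(G(a),G'(a'))=
R\Gamma(T,G^*\otimes G'\otimes\Sym^{a'-a}V\otimes L^{(a'-a)n}).$$
By \cite{Orlov} and Serre vanishing, the bundles $G_j(a)$ with
$0\leq a<\rk V$, ordered first by $a$ and then by $j$, form a full
strong exceptional collection. We may also assume that the bundles
$G_j^*\otimes G_i(a)$ are globally generated for $a\geq1$.

Put $B=G_1(1)$, and let $F=G_i(a)$ be a member that comes after $B$. We
claim that for every $j$ the composition map
\begin{equation}\label{mult}
\Hom(G_j,B)\otimes\Hom(B,F)\to\Hom(G_j,F)
\end{equation}
is surjective. For $a=1$, apply Serre vanishing to the kernel $K_i$ of
the surjection $\Hom(G_1,G_i)\otimes G_1\to G_i$. For $a\geq2$, recall
that for fixed bundles $W,W'$ on $T$, the multiplication map
$$H^0(W\otimes L^n)\otimes H^0(W'\otimes L^{n'})\to
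H^0(W\otimes W'\otimes L^{n+n'})$$
is surjective when $n$ and $n'$ are large. Combine this with Serre
vanishing for the kernel of the natural surjection
$$(G_j^*\otimes G_1\otimes V)\otimes
(G_1^*\otimes G_i\otimes\Sym^{a-1}V)\to
G_j^*\otimes G_i\otimes\Sym^aV.$$
This proves the claim.

Now mutate $G_2,\dots,G_p$ to the right through $B$. Since
$G_j^*\otimes B$ is globally generated, we obtain vector bundles $R_j$
with exact sequences
$$0\to G_j\to\Hom(G_j,B)^*\otimes B\to R_j\to0.$$
The resulting full exceptional collection is
$$(G_1,B,R_2,\dots,R_p,G_2(1),\dots,G_p(1),G_1(2),\dots).$$
It is strong. Indeed, mutation gives
$\RHom(R_j,R_{j'})=\RHom(G_j,G_{j'})$. The exact sequences show that
$\RHom(G_1,R_j)$ and $\RHom(B,R_j)$ lie in degree zero. By
(\ref{mult}), so does $\RHom(R_j,F)$ for every later member
$F=G_i(a)$. All members are spanned by $G_1$.

It remains to check positivity for the head $(G_1,B)$. For large $n$ we
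have $t=\dim\Hom(G_1,B)>\max(2,\rk G_1)$. Since $G_1^*\otimes B$ is
globally generated, skyscraper sheaves are positive by
Lemma~\ref{crit}(1).

Next consider $R_j$ and $G_i(1)$, with $i,j\geq2$. The evaluation maps
from $B$ are surjective, with kernels $G_j$ and $K_i(1)$. Both kernels
are spanned by $G_1$, and $\Ext^1(G_1,-)$ vanishes on both. So
Lemma~\ref{crit}(4) applies.

Finally let $F=G_i(a)$ with $a\geq2$. The structure map of $M(F)$ is
surjective by (\ref{mult}) with $j=1$. Put
$F'=\Hom(G_2(1),F)\otimes G_2(1)$, which is positive by the previous
paragraph. The map $\Hom(B,F')\to\Hom(B,F)$ is obtained from the
surjection $\Hom(G_1,G_2)\otimes G_2^*\to G_1^*$ by tensoring with
$G_i\otimes\Sym^{a-1}V\otimes L^{(a-1)n}$ and taking sections. It is
surjective for large $n$, so Lemma~\ref{crit}(3) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abouzaid}
M. Abouzaid, \emph{Morse homology, tropical geometry, and homological
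mirror symmetry for toric varieties}. Selecta Math., {\bf 15} (2009).

\bibitem{ARS}
M. Auslander, I. Reiten and S. Smal\o, \emph{Representation theory of
Artin algebras}. Cambridge University Press, 1995.

\bibitem{Cox}
M. Ballard et al., \emph{King's conjecture and the Cox category}.
arXiv:2501.00130.

\bibitem{Bondal}
A. Bondal, \emph{Representations of associative algebras and coherent
sheaves}. Izv. Akad. Nauk SSSR Ser. Mat., {\bf 53} (1989).

\bibitem{Chan}
K. Chan, \emph{Holomorphic line bundles on projective toric manifolds
from Lagrangian sections of their mirrors by SYZ transformations}. Int.
Math. Res. Not. (2009).

\bibitem{CM}
L. Costa and R. M. Mir\'o-Roig, \emph{Tilting sheaves on toric
varieties}. Math. Z., {\bf 248} (2004).

\bibitem{DP}
C. De Concini and C. Procesi, \emph{Complete symmetric varieties II.
Intersection theory}. Adv. Stud. Pure Math., {\bf 6} (1985).

\bibitem{Efimov}
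A. Efimov, \emph{Maximal lengths of exceptional collections of line
bundles}. J. London Math. Soc., {\bf 90} (2014).

\bibitem{FLTZ}
B. Fang, C.-C. M. Liu, D. Treumann and E. Zaslow, \emph{T-duality and
homological mirror symmetry for toric varieties}. Adv. Math., {\bf 229}
(2012).

\bibitem{HP06}
L. Hille and M. Perling, \emph{A counterexample to King's conjecture}.
Compos. Math., {\bf 142} (2006).

\bibitem{HP11}
L. Hille and M. Perling, \emph{Exceptional sequences of invertible
sheaves on rational surfaces}. Compos. Math., {\bf 147} (2011).

\bibitem{HP14}
L. Hille and M. Perling, \emph{Tilting bundles on rational surfaces and
quasi-hereditary algebras}. Ann. Inst. Fourier, {\bf 64} (2014).

\bibitem{Kawamata}
Y. Kawamata, \emph{Derived categories of toric varieties}. Michigan
Math. J., {\bf 54} (2006).

\bibitem{Keel}
S. Keel, \emph{Intersection theory of moduli space of stable
$n$-pointed curves of genus zero}. Trans. Amer. Math. Soc., {\bf 330}
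(1992).

\bibitem{King}
A. King, \emph{Tilting bundles on some rational surfaces}. Preprint,
1997.

\bibitem{Kuwagaki}
T. Kuwagaki, \emph{The nonequivariant coherent-constructible
correspondence for toric stacks}. Duke Math. J., {\bf 169} (2020).

\bibitem{LP}
Y. Lekili and A. Polishchuk, \emph{Arithmetic mirror symmetry for genus
1 curves with $n$ marked points}. Selecta Math., {\bf 23} (2017).

\bibitem{OS}
Y.-G. Oh and Y.-H. Suen, \emph{Lagrangian multi-sections and their
toric equivariant mirror}. arXiv:2211.12191.

\bibitem{Opper}
S. Opper, \emph{Spherical objects, transitivity and auto-equivalences
of Kodaira cycles via gentle algebras}. arXiv:2011.08288.

\bibitem{Orlov}
D. Orlov, \emph{Projective bundles, monoidal transformations, and
derived categories of coherent sheaves}. Izv. Ross. Akad. Nauk Ser.
Mat., {\bf 56} (1992).

\bibitem{Payne}
S. Payne, \emph{Toric vector bundles, branched covers of fans, and the
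resolution property}. J. Algebraic Geom., {\bf 18} (2009)
(math/0605537).

\bibitem{Suen}
Y.-H. Suen, \emph{Tropical Lagrangian multi-sections and toric vector
bundles}. arXiv:2106.05705.

\bibitem{TU}
J. Tevelev and G. Urz\'ua, \emph{Categorical aspects of the
Koll\'ar--Shepherd-Barron correspondence}. arXiv:2204.13225.

\end{thebibliography}
\end{document}
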